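\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{main}{Theorem}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{question}[equation]{Question}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H^{n-1}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Vol}{\operatorname{Vol}}

\begin{document}

\title[Nodal sets and growth exponents in higher dimensions]{Nodal sets and growth exponents of Laplace eigenfunctions in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Roy-Fortin bounded the nodal length of a Laplace eigenfunction on a surface from both sides by its average growth on wavelength disks, and asked whether this persists in higher dimensions. We answer the question. The lower bound holds on every closed smooth manifold. The upper bound fails on every closed manifold of dimension $n\ge3$: for a suitable smooth metric, the average growth stays bounded along a sequence of eigenfunctions whose nodal volume exceeds $\lambda^{1/2+\epsilon}$. In particular, Yau's upper bound fails by a power already in dimension three. We also prove a two-sided substitute that is valid in all dimensions.
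\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Nodal sets}
Let $(M,g)$ be a closed connected $C^\infty$ Riemannian manifold of dimension $n\ge2$. We consider real functions $\phi_\lambda\not\equiv0$ with $\Delta_g\phi_\lambda+\lambda\phi_\lambda=0$, $\lambda>0$, and their nodal sets $Z_\lambda=\{\phi_\lambda=0\}$. Yau conjectured that $\HH(Z_\lambda)$ is comparable to $\lambda^{1/2}$, and Donnelly and Fefferman \cite{DF} proved this for analytic metrics. For smooth metrics, the inequality
\begin{equation}\label{yau}
\HH(Z_\lambda)\ge c\lambda^{1/2}
\end{equation}
is due to Br\"uning \cite{Br} on surfaces and to Logunov \cite{L2} in general. Logunov \cite{L1} also obtained a polynomial upper bound.

Three recent preprints of OpenAI decide the conjectured upper bound. It holds on surfaces \cite{O1}. The ratio $\HH(Z_\lambda)/\lambda^{1/2}$ is unbounded for some metrics on $S^3$ and $S^2\times\mathbb T^2$ \cite{O2}. It grows like a power of $\lambda$ for a metric on $S^4\times S^1$, and hence on products in every dimension $n\ge5$ \cite{O3}. These papers give no power in dimensions three and four.

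\subsection{The average local growth}
Fix $0<\alpha<1$ and $0<k_0\le1$. With $B_p(r)$ denoting a geodesic ball, put
\[
\beta(p,r)=\log\frac{\sup_{B_p(r)}|\phi_\lambda|}{\sup_{B_p(\alpha r)}|\phi_\lambda|},\qquad
A(\lambda)=\frac1{\Vol(M)}\int_M\beta(p,k_0\lambda^{-1/2})\,dV(p).
\]
Confirming a prediction of Nazarov, Polterovich and Sodin \cite{NPS}, Roy-Fortin \cite{RF} showed that for $n=2$, small $k_0$ and suitable $\alpha$,
\begin{equation}\label{RF}
c\lambda^{1/2}A(\lambda)\le\HH(Z_\lambda)\le C\lambda^{1/2}(A(\lambda)+1).
\end{equation}
An $L^q$ version is in \cite{RF2}. By \cite{O1}, $A(\lambda)$ is therefore bounded on every smooth surface. It remains to decide whether \eqref{RF} holds for $n\ge3$, as asked in \cite[Section 7.1]{RF}. The failure of Yau's conjecture does not settle this, because $A(\lambda)$ may be unbounded too.

The closest results toward the left inequality concern Euclidean harmonic functions. Logunov, Priya and Sartori \cite{LPS} bounded their nodal volume below by the power $1-\epsilon$ of the doubling index, and Wang \cite{W} reached the linear bound. Wang's proof uses holomorphic extension and does not cover variable coefficients.

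\subsection{Results}
One half of \eqref{RF} is always true.

\begin{main}\label{t1}
Let $n\ge2$, and let $k_0$ be small enough in terms of $(M,g)$. There is $c=c(M,g,\alpha,k_0)>0$ such that every eigenfunction satisfies
\[
\HH(Z_\lambda)\ge c\lambda^{1/2}A(\lambda).
\]
\end{main}

The other half is special to surfaces.

\begin{main}\label{t2}
For each $n\ge3$ there is $\epsilon>0$ with the following property. Every closed connected smooth $n$-manifold carries a $C^\infty$ metric and eigenfunctions $\phi_{\lambda_i}$, $\lambda_i\to\infty$, such that
\[
A(\lambda_i)\le C\qquad\text{and}\qquad\HH(Z_{\lambda_i})\ge\lambda_i^{1/2+\epsilon}.
\]
Here $C$ is independent of $i$, $\alpha$ and $k_0$. On $S^n$ the metric can be taken in any $C^\infty$ neighbourhood of the round one.
\end{main}

So no function of $A(\lambda)$ bounds $\lambda^{-1/2}\HH(Z_\lambda)$. Theorem \ref{t2} also extends the power law of \cite{O3} to dimensions three and four, and to arbitrary topology.

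The defect of $A(\lambda)$ is that it looks at a single scale. For $\tau>0$ define the \emph{growth radius}
\[
r_\tau(p)=\sup\{r\le k_0\lambda^{-1/2}:\ \beta(p,s)\le\tau\text{ for all }0<s\le r\}.
\]

\begin{main}\label{t3}
Let $n\ge2$, and let $k_0$ be small enough. For every $\tau\ge\tau_0(M,g,\alpha)$ there are $c,C>0$ such that every eigenfunction satisfies
\[
c\int_M\frac{dV(p)}{r_\tau(p)}\le\HH(Z_\lambda)\le C\int_M\frac{dV(p)}{r_\tau(p)}.
\]
\end{main}

\subsection{Outline of the proofs and organization}
In Section \ref{s2} we derive Theorems \ref{t1} and \ref{t3} from a local statement, Theorem \ref{local}, which contains the linear bound of \cite{W} for equations with Lipschitz coefficients. Its proof, in Section \ref{s4}, replaces complex analysis by the results of Logunov and Malinnikova \cite{LM}. The idea of following doubling indices across scales comes from \cite{L2,LPS}, and fractional moments play a part in \cite{W} as well.

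Section \ref{s3} reduces Theorem \ref{t2} to a perturbation statement, proved in Sections \ref{s5}--\ref{s7}. The general scheme is that of \cite{O3}:
\begin{itemize}
\item[i.] dig radial wells, repeatedly, in a prospective profile $V$ for $\lambda^{-1/2}\log|\phi_\lambda|$;
\item[ii.] realize $V$ by a Gaussian sum of wave packets, glued to a spherical harmonic, whose $1$-jet never vanishes;
\item[iii.] correct the coefficients to get an exact, simple eigenvalue, and iterate.
\end{itemize}
The repetition in \cite{O3} needs a four-dimensional base, to which a circle is then added. We instead flatten the profile by lamination, a standard device of convex integration, before each round of wells. This works for $n=3$ and makes the profile exactly self-similar. We then thin out the wells above the wavelength and keep them all below it, which separates $A(\lambda)$ from the nodal volume. We also supply a correction that needs no extra circle; exact examples in dimension three were first obtained in \cite{O2}. Arbitrary topology is handled by Burq's device of two weights \cite{Bu}. No result of \cite{O1,O2,O3} is used in the proofs. Section \ref{s8} contains some comments.

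\smallskip
\textsc{Notation.} Euclidean balls are written $D(x,r)$, Lebesgue measure $|\cdot|$, and averages $\fint$. The positive constants $c,C$ change from line to line.

\section{Lower bound for the size of the nodal set}\label{s2}

Let $F\not\equiv0$ be a real solution of
\begin{equation}\label{eq}
\dv(a\nabla F)+qF=0\quad\text{in }D(0,5)\subset\R^n.
\end{equation}
Here $a$ is symmetric and $\Lambda$-Lipschitz, $\Lambda^{-1}\le a\le\Lambda$, and $\|q\|_\infty\le\epsilon_0(n,\Lambda)$ is small. Set
\begin{gather*}
m(x,r)=\log\sup_{D(x,r)}|F|,\qquad N(x,r)=\sup_{D(y,s)\subset D(x,r)}\big(m(y,s)-m(y,s/2)\big),\\
\rho_t(x)=\sup\{r\le1:\ N(x,r)\le t\}\qquad(|x|\le3),
\end{gather*}
with $\sup\emptyset=0$. The index $N$ increases with the ball, so $\rho_t$ is $1$-Lipschitz. The almost monotonicity of the doubling index (\cite{GL}, \cite[Section 2.3]{LM}) gives constants $K\ge5$ and $C$, depending on $n$ and $\Lambda$, with
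\begin{equation}\label{mono}
N(x,r)\le C\big(1+m(x,Kr)-m(x,r)\big)\qquad\text{if }D(x,Kr)\subset D(0,4).
\end{equation}

\begin{theorem}\label{local}
Let $\mu$ be the restriction of $\HH$ to $\{F=0\}$. There is $N_0=N_0(n,\Lambda)$ such that
\begin{itemize}
\item[(a)] $\int_{D(0,2)}\rho_{N_0}^{-1}\le C\big(1+\mu(D(0,3))\big)$;
\item[(b)] $m(0,1)-m(0,\alpha)\le C_\alpha\big(1+\mu(D(0,3))\big)$ for $0<\alpha<1$;
\item[(c)] $\mu(D(0,1))\le C_t\int_{D(0,2)}\rho_t^{-1}$ for $t\ge N_0$.
\end{itemize}
The constants depend only on $n$, $\Lambda$ and their subscripts.
\end{theorem}

\subsection{Proof of Theorem \ref{t1}}
Let $R=k_0\lambda^{-1/2}$ and $F(x)=\phi_\lambda(\exp_p(Rx))$. For small $k_0$ this function solves \eqref{eq}, with $\Lambda$ independent of $p$ and $\lambda$, and the chart distorts distances by at most a factor $2$ after scaling. By (b),
\[
\beta(p,R)\le C\big(1+R^{1-n}\HH(Z_\lambda\cap B_p(3R))\big).
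\]
Integrating in $p$ gives $A(\lambda)\le C(1+R\,\HH(Z_\lambda))$, and \eqref{yau} absorbs the first term. \qed

\subsection{Proof of Theorem \ref{t3}}
Keep the same chart, and let $p'=\exp_p(Rx)$ with $|x|\le2$. If $N(x,r)\le N_0$ and $s\le r/2$, then
\[
\beta(p',Rs)\le m(x,2s)-m(x,\alpha s/2)\le\tau_0:=N_0\lceil\log_2(4/\alpha)\rceil.
\]
Hence $r_\tau(p')\ge R\rho_{N_0}(x)/2$ for $\tau\ge\tau_0$. Conversely, if $Rr<r_\tau(p')$, then $m(x,r/2)-m(x,r/2K)\le C\tau$. By \eqref{mono}, $N(x,r/2K)\le t$ for some $t=t(\tau)\ge N_0$. Hence $\rho_t(x)\ge r_\tau(p')/(2KR)$. Now (a) and (c) give
\[
c\,\HH(Z_\lambda\cap B_p(R))\le\int_{B_p(2R)}\frac{dV}{r_\tau}\le C\big(R^{n-1}+\HH(Z_\lambda\cap B_p(3R))\big).
\]
Integrate in $p$, divide by $R^n$, and use \eqref{yau} again. \qed

\section{Failure of the upper bound}\label{s3}

For all $\alpha$ and $k_0$, the quantity $A(\lambda)$ is at most
\[
\bar A(\lambda)=\frac1{\Vol(M)}\int_M\log\frac{\sup_{B_p(\lambda^{-1/2})}|\phi_\lambda|}{|\phi_\lambda(p)|}\,dV(p).
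\]

\begin{proposition}\label{step}
Let $n\ge3$. There is $\epsilon=\epsilon(n)>0$ such that on every closed connected $n$-manifold $M$ one can find a constant $C_*$ and a nonempty set $\mathcal G$ of smooth metrics, containing the round metric if $M=S^n$, with the following property. For every $g\in\mathcal G$ and every $l$, each $C^\infty$ neighbourhood of $g$ contains a metric in $\mathcal G$ with a simple eigenvalue $\lambda>l$ for which
\begin{equation}\label{open}
0\text{ is a regular value of }\phi_\lambda,\qquad\bar A(\lambda)<C_*,\qquad\HH(Z_\lambda)>\lambda^{1/2+\epsilon}.
\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{t2}]
A simple eigenvalue and its suitably normalized eigenfunction depend continuously on the metric, in the $C^\infty$ topology. Near a function having $0$ as a regular value, the nodal volume and $\int\log|\phi|$ are continuous. So the metrics with a simple eigenvalue $\lambda>l$ satisfying \eqref{open} form an open set $\mathcal O_l$. The closure $\overline{\mathcal G}$ in the space of smooth metrics is a Baire space, and by the proposition each $\mathcal O_l\cap\overline{\mathcal G}$ is dense in it. Thus $\bigcap_l\mathcal O_l$ meets $\overline{\mathcal G}$ in a dense subset, and any metric in this subset will do.
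\end{proof}

\section{Nodal set and growth of solutions with small potential}\label{s4}

We prove Theorem \ref{local}. For small $\epsilon_0$, equation \eqref{eq} has a solution $\psi$ with $\frac12\le\psi\le2$ and $|\nabla\psi|\le C$ on $D(0,9/2)$. Then $u=F/\psi$ solves $\dv(\psi^2a\nabla u)=0$. Replacing $F$ by $u$ changes $m$ and $N$ by at most $2$. So we may work with $u$, and from now on $m,N,\rho_t$ refer to it. All balls below lie in $D(0,4)$.

\subsection{Known tools}
The index of a cube $Q$ of side $s(Q)$ is
\[
N(Q)=\sup\{m(x,10nr)-m(x,r):\ x\in Q,\ r\le s(Q)\}.
\]
We use three facts, with constants depending on the dimension and on the ellipticity and Lipschitz bounds. In the last two, $20nQ$ must lie in the domain.
\begin{itemize}
\item[(T1)] \cite[Theorem 2.1]{LM} There is $\kappa\in(0,1)$ such that, if $E\subset D(x,r)$ and $|E|\ge\frac12|D(x,r)|$, then $m(x,r)\le C+\kappa\log\sup_E|u|+(1-\kappa)m(x,2r)$.
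\item[(T2)] (Logunov; see \cite[Lemma A]{LM}.) There are $s_0,N_0,c>0$ and an integer $B>1$ such that, if $s(Q)<s_0$ and $Q$ is cut into $B^n$ equal cubes, fewer than $B^{n-1-c}$ of them have index at least $\max(N(Q)/2,N_0)$.
\item[(T3)] (Hardt and Simon \cite{HS}; see \cite[Lemma 3.1]{LM}.) If $N(Q)\le t$, then $\mu(Q)\le C_t\,s(Q)^{n-1}$.
\end{itemize}

After enlarging $K$, fact (T2) gives, for $\eta>0$ and $0<\delta\le1$,
\begin{equation}\label{count}
\big|\{y\in D(x,r):\ N(y,\delta r)>\max(\eta N(x,Kr),N_0)\}\big|\le C_\eta\,\delta^{1+c/2}r^n.
\end{equation}
Indeed, the cube $Q$ of side $4r$ centred at $x$ has $s(Q)<s_0$ and $N(Q)\le CN(x,Kr)$. Subdivide it $l$ times, with $B^{-l}$ comparable to $\delta$. If a final cube has index above $\max(2^{-j}N(Q),N_0)$, then all but at most $j$ of its ancestors are exceptional in (T2). So there are at most $C_j(l+1)^jB^{(n-1-c)l}$ such cubes. For $j=j(\eta)$, the set in \eqref{count} lies within distance $\delta r$ of them.

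Choosing $\eta$ in terms of $u$, we obtain in particular, for small $\delta$,
\begin{equation}\label{small}
|\{y\in D(0,3):\ N(y,\delta)>N_0\}|\le C_u\,\delta^{1+c/2}.
\end{equation}
We take $N_0\ge2$, and so large that by Harnack's inequality $N(x,r)>N_0$ forces a zero of $u$ in $D(x,2r)$. Write $\rho=\rho_{N_0}$.

\subsection{Intermediate results}

\begin{lemma}\label{mean}
For every real $t$, $\ m(x,r)\le t+C+C\fint_{D(x,2r)}(\log|u|-t)_+$.
\end{lemma}

\begin{proof}
Normalize so that $x=0$, $r=1$, $t=0$, and put $I=\int_{D(0,2)}\log^+|u|$. Let $1\le s<s'\le2$, $d=(s'-s)/2$ and $|y|\le s$. By Chebyshev's inequality, $\log|u|\le CId^{-n}$ on half of $D(y,d)$. Hence (T1) gives
\[
m(0,s)\le(1-\kappa)m(0,s')+C+CI(s'-s)^{-n}.
\]
Iterate this along $s_i=2-\sigma^i$, where $1-\kappa<\sigma^n<1$. The resulting series converges, and $m(0,s_i)$ is bounded.
\end{proof}

\begin{lemma}\label{chain}
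Let $0<\alpha<1$, and let $\sigma$ be a $1$-Lipschitz function on $D(x,2r)$ with $0<\sigma\le\alpha r/2$. Then
\[
m(x,r)-m(x,\alpha r)\le C_\alpha\Big(1+r\fint_{D(x,2r)}\frac{N(y,\sigma(y))}{\sigma(y)}\,dy\Big).
\]
\end{lemma}

\begin{proof}
Put $w(y)=2\int_{1/2}^1m(y,s\sigma(y))\,ds$. If $h=|y-y'|$ is small, then $m(y',s\sigma(y'))$ lies between the two numbers $m(y,s\sigma(y)\pm2h)$. Integrating in $s$,
\[
|w(y')-w(y)|\le\frac{8h}{\sigma(y)}\big(m(y,\sigma(y)+2h)-m(y,\sigma(y)/2-2h)\big).
\]
So $w$ is locally Lipschitz and $|\nabla w|\le8N(y,\sigma)/\sigma$.

Let $t$ be the mean of $w$ on $D(x,2r)$. Since $\log|u|\le w$, Lemma \ref{mean} gives $m(x,r)\le t+C+C\fint|w-t|$. Since $w\le m(x,\alpha r)$ on $D(x,\alpha r/2)$, we also have $t\le m(x,\alpha r)+C_\alpha\fint|w-t|$. Poincar\'e's inequality completes the proof.
\end{proof}

Taking $\sigma$ constant and using \eqref{mono}, we get for $0<\delta\le\frac12$
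\begin{equation}\label{avg}
N(x,r)\le C+\frac C\delta\fint_{D(x,2Kr)}N(y,\delta r)\,dy.
\end{equation}

The next lemma finds a piece of the nodal set that belongs to one scale only.

\begin{lemma}\label{base}
Suppose that $D(x,4r)\subset D(0,3)$, $N(x,r)>N_0$ and $N(x,4r)\le t$. Then, for some $c_t>0$,
\[
\mu\{z\in D(x,3r):\ c_tr\le\rho(z)\le4r\}\ge c_tr^{n-1}.
\]
\end{lemma}

\begin{proof}
For $z\in D(x,3r)$ we have $D(x,r)\subset D(z,4r)$, so $\rho(z)\le4r$. Rescale so that $x=0$, $r=1$ and $m(0,4)=0$. Then $m(0,2)\ge-t$ and $u$ has a zero in $D(0,2)$. Such solutions are bounded in $C^{1,1/2}_{\rm loc}$, and every limit of them is a nonzero solution of an equation of the same kind, with a zero in $\overline{D(0,2)}$. The limit has a regular zero in $D(0,5/2)$: touch its nodal set by a small zero-free ball and apply Hopf's lemma.

By compactness, $u$ has a zero $z_0\in D(0,5/2)$ with $|\nabla u(z_0)|\ge c_t$. So $|\nabla u-\nabla u(z_0)|\le\frac12|\nabla u(z_0)|$ on $D(z_0,2c)$, for some $c=c(t)$. This implies $N(z_0,2c)\le\log6<N_0$. It also shows that the nodal set in $D(z_0,c)$ is a Lipschitz graph of measure at least a constant times $c^{n-1}$. On this graph $\rho\ge c$.
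\end{proof}

\subsection{Summation over scales}
Let $L=6K^3$. Define $G=N^{1/2}$ where $N>N_0$, and $G=0$ elsewhere.

\begin{proposition}\label{carleson}
With $\mathcal R=\{(x,r):\ r>0,\ |x|+2Lr<3\}$, we have
\[
I:=\iint_{\mathcal R}G(x,r)\,\frac{dx\,dr}{r^2}\le C\mu(D(0,3)).
\]
\end{proposition}

\begin{proof}
The function $N$ is bounded on $\mathcal R$, so $I<\infty$ by \eqref{small}. Fix a small $\eta>0$ and $(x,r)\in\mathcal R$, and write $N^+=N(x,2K^2r)$. By \eqref{count} there is $\delta=\delta(\eta)\le\frac12$ such that $N(y,\delta r)\le\max(\eta N^+,N_0)$ for all $y\in D(x,2Kr)$ outside a set of measure $\eta\delta r^n$. On that set $N(y,\delta r)\le N^+$. Off it, $N(y,\delta r)\le N_0+(\eta N^+)^{1/2}G(y,\delta r)$. Put
\[
X=\frac1\delta\fint_{D(x,Lr)}G(y,\delta r)\,dy,\qquad Y=\fint_{D(x,Lr)}G(y,r/2)\,dy.
\]
Then \eqref{avg} gives $N(x,r)\le C_\eta+C\eta N^++C(\eta N^+)^{1/2}X$, whence
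\[
G(x,r)\le C_\eta+C\eta^{1/4}\big((N^+)^{1/2}+X\big).
\]
Applying \eqref{avg} at the radius $2K^2r$ gives $N^+\le C+C\sup N(y,r/4)$, where $y$ ranges over $D(x,4K^3r)$. Since $N(y,r/4)\le N(y',r/2)$ for $|y'-y|\le r/4$, it follows that $(N^+)^{1/2}\le C+CY$. Therefore $G(x,r)\le C_\eta+C\eta^{1/4}(X+Y)$.

If $Y$ is large in terms of $\eta$, the constant $C_\eta$ is at most $\eta^{1/4}Y$. Otherwise $N^+$ is bounded in terms of $\eta$, and Lemma \ref{base} applies unless $G(x,r)=0$. In all cases,
\[
G(x,r)\le C\eta^{1/4}(X+Y)+C_\eta r^{1-n}\mu\{z\in D(x,3r):\ c_\eta r\le\rho(z)\le4r\}.
\]
Integrate this against $dx\,dr/r^2$. If $(x,r)\in\mathcal R$, $|y-x|<Lr$ and $s\le r/2$, then $(y,s)\in\mathcal R$. So Fubini's theorem and the substitutions $s=\delta r$ and $s=r/2$ show that $X$ and $Y$ each contribute at most $I$. In the last term a given $z$ is counted only for $\rho(z)/4\le r\le\rho(z)/c_\eta$, and $\int dr/r$ over this range is a constant. Thus $I\le C\eta^{1/4}I+C_\eta\mu(D(0,3))$, and we take $\eta$ small.
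\end{proof}

\subsection{Conclusion}
For $|x|<2$ we have $\rho(x)^{-1}\le2L+\int_0^{1/2L}G(x,r)r^{-2}dr$. So (a) follows from Proposition \ref{carleson}.

For (b), apply Lemma \ref{chain} on the unit ball with $\sigma=\max(\frac12\min(\rho,\alpha),\delta)$. Where $\rho>\delta$, we have $\sigma<\rho$, so $N(y,\sigma)/\sigma\le2N_0(\rho^{-1}+\alpha^{-1})$. By \eqref{small}, the set $\{\rho\le\delta\}$ contributes at most $C_u\delta^{c/2}$. Let $\delta\to0$ and use (a).

For (c), note that \eqref{small} also bounds the volume of small neighbourhoods of $\{\rho_t=0\}$, so this set is $\HH$-null. By (T3), $\mu(D(x,\rho_t(x)/K))\le C_t\rho_t(x)^{n-1}$ if $K$ is large enough. If $|x-z|<\rho_t(z)/2K$, then $z\in D(x,\rho_t(x)/K)$ and $\rho_t(x)\le2\rho_t(z)$. By Fubini's theorem,
\[
\mu(D(0,1))\le C\int_{D(0,2)\cap\{\rho_t>0\}}\frac{\mu(D(x,\rho_t(x)/K))}{\rho_t(x)^n}\,dx\le C_t\int_{D(0,2)}\rho_t^{-1}.
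\]
This proves Theorem \ref{local}. \qed

\section{A self-similar profile}\label{s5}

\subsection{Admissible functions and cells}
From now on $n\ge3$. Let $E\ge0$. A smooth function $V$ is \emph{$(g,E)$-admissible} at a point, with \emph{margin} $c>0$, if there is a tangent vector $\xi$ at that point with
\[
dV(\xi)=0,\qquad|\xi|^2=|\nabla V|^2+E,\qquad\nabla^2V(\nabla V,\nabla V)+\nabla^2V(\xi,\xi)\ge c.
\]
This is the bracket condition of H\"ormander \cite{H}. Where $dV\ne0$, it is open in $E$, the $2$-jet of $V$ and the $1$-jet of $g$. Moreover $(\varrho^2g,E)$-admissibility is equivalent to $(g,\varrho^2E)$-admissibility.

For the Euclidean metric and $E=0$ we simply say \emph{admissible}. This means that $p=\nabla V\ne0$ and that, with $\hat p=p/|p|$, the Hessian lies in the open set
\[
\mathcal A_p=\{H:\ H(\hat p,\hat p)+H(e,e)>0\text{ for some unit vector }e\perp p\}.
\]
We refer to $H(\hat p,\hat p)+H(e,e)$ as the \emph{test} against $e$. Admissibility is invariant under similarities and under multiplication by positive constants.

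Write $x=(x_1,x')$. Let $f$ be the smooth function with $f(1)=0$, $f'(r)=e^{-1/(r(1-r))}$ on $(0,1)$ and $f'=0$ elsewhere. It satisfies $|f'f''|\le\frac18$. Put
\[
V_\circ(x)=x_1+f(|x'|),\qquad\Omega^+=(0,1)\times\{0<|x'|<1\}.
\]
As $n\ge3$, there is an angular unit vector $e$, orthogonal to $e_1$ and to $(0,x')$. The test of $V_\circ$ against it is $f'^2f''/(1+f'^2)+f'/|x'|$, which is positive on $\Omega^+$. Since $|\nabla V_\circ|>1$ there, we can fix $b>0$ so small that $\Omega=(b,1-b)\times\{b<|x'|<1-b\}$ satisfies
\[
\Gamma_0:=\frac1{|\Omega^+|}\int_\Omega|\nabla V_\circ|>1.
\]
A \emph{cell} of a function $V$, of \emph{size} $\theta$ and \emph{slope} $\gamma>0$, is a set $S(\Omega)$, where $S$ is a similarity of ratio $\theta$ and $V\circ S-\gamma\theta V_\circ$ is constant on $\Omega$.

\begin{proposition}\label{selfsim}
There is $w\in C_c^\infty(\Omega)$ such that $V_\circ+w$ is admissible on $\overline\Omega$ and has $P$ cells $S_1(\Omega),\dots,S_P(\Omega)$, with disjoint closures in $\Omega$, all of the same size $\theta$ and the same slope $\gamma$, where
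\[
\theta<1<\gamma,\qquad\gamma\theta<1,\qquad\Gamma:=P\theta^n\gamma>1.
\]
\end{proposition}

\subsection{Flattening}

\begin{lemma}\label{flat}
Let $V$ be admissible at $x_0$, let $p=\nabla V(x_0)$, and let $\eta>0$. For every small $r$ one can modify $V$ on a compact subset of $D=D(x_0,r)$ so that it is admissible on $D$, satisfies $|\nabla V-p|<\eta$ there, and has the following property. There are finitely many disjoint balls, filling a fraction at least $1-\eta$ of $D$, on each of which $V=h(x\cdot e)$ for some unit vector $e$ and some $h$ with $h',h''>0$.
\end{lemma}

\begin{proof}
For $H,H'\in\mathcal A_p$, say that $H$ \emph{passes to} $H'$ with \emph{loss} $\delta$ if there is $v\in C_c^\infty(D(0,1))$ such that $H+\nabla^2v\in\mathcal A_p$ everywhere and $H+\nabla^2v=H'$ on an open set of relative measure greater than $1-\delta$. Passages can be composed, and their losses add. For this, fill most of the open set with disjoint balls and insert rescaled copies of the second function.

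Suppose that $e$ is a unit vector, $s\in\R$, and $H+ts\,e\otimes e\in\mathcal A_p$ for $-10/\delta\le t\le1$. Then $H$ passes to $H+s\,e\otimes e$ with loss $\delta$. Indeed, take a smooth $1$-periodic $\varphi$ with $-10/\delta\le\varphi''\le1$ and $\varphi''=1$ on an interval of length $1-\delta/2$. Take a cutoff $0\le\chi\le1$ equal to $1$ on most of the ball. For large $i$, the function $v=si^{-2}\chi(x)\varphi(i\,x\cdot e)$ works, since $\nabla^2v=s\chi\varphi''\,e\otimes e+O(1/i)$.

Let $H=\nabla^2V(x_0)$. Choose an orthonormal basis such that $e_1=\hat p$ and the test of $H$ against $e_2$ is positive. Put $s=\|H\|+1$, and let $R$ be large in terms of $s$ and $\delta$. We make the following moves.
\begin{itemize}
\item[i.] Add $R\,e_3\otimes e_3$. The test against $e_2$ is unaffected.
\item[ii.] Add $R\,e_j\otimes e_j$ for each $j\ne1,3$. The test against $e_3$ is now positive and unaffected.
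\item[iii.] Add $s\,e_1\otimes e_1$. The test against $e_3$ stays above $R-2s-10s/\delta>0$.
\item[iv.] The matrix is now at least the identity. Subtract $n$ nonnegative matrices of rank at most one to reach $e_1\otimes e_1$. Every matrix involved is at least $e_1\otimes e_1$, and so lies in $\mathcal A_p$.
\end{itemize}
Thus $H$ passes to $\hat p\otimes\hat p$ with loss $2n\delta<\eta/2$, by means of some $v$.

Set $V_r=V+r^2v((x-x_0)/r)$. As $r\to0$, we have $\nabla V_r=p+o(1)$ and $\nabla^2V_r=H+\nabla^2v+o(1)$ on $D$, so $V_r$ is admissible there. On an open set of relative measure greater than $1-\eta/2$ we have $\nabla^2V_r=\hat p\otimes\hat p+o(1)$. Fill most of this set with finitely many disjoint balls. In such a ball, with centre $y$, let $e$ be the direction of $\nabla V_r(y)$ and put
\[
\widetilde V(x)=V_r(y)+\nabla V_r(y)\cdot(x-y)+\tfrac12\big(e\cdot(x-y)\big)^2.
\]
The difference $\widetilde V-V_r$ and its gradient vanish at $y$, and its Hessian is $o(1)$ on the ball. Multiply it by a fixed cutoff, rescaled to the ball and equal to $1$ on most of it. The product still has Hessian $o(1)$, and we add it to $V_r$.
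\end{proof}

\subsection{Wells}

\begin{lemma}\label{wells}
Let $V$ be admissible on the closure of a nonempty bounded open set $U$. One can modify it on a compact subset of $U$ to an admissible function $V'$ having finitely many cells $\Omega_i$, with disjoint closures in $U$, whose sizes and slopes satisfy $\gamma_i\theta_i<1$, and such that
\[
\sum_i\int_{\Omega_i}|\nabla V'|>\int_U|\nabla V|.
\]
\end{lemma}

\begin{proof}
Apply Lemma \ref{flat} on a small ball $D$ about $x_0\in U$, and consider a piece on which, after a rotation, $V=h(x_1)$. Fill most of the piece with finitely many cubes $I\times Q'$. For each cube fix $\chi\in C_c^\infty(I)$, with $0\le\chi\le1$, equal to $1$ on most of $I$. Fill most of $Q'$ with finitely many disjoint $(n-1)$-dimensional balls $\{|x'-y|\le\ell\}$ of very small radii. Over each of them, replace $V$ by $h(v)$, where
\[
v=x_1+\ell\chi(x_1)f(r),\qquad r=|x'-y|/\ell.
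\]
The direction of $\nabla v$ is $n_1e_1+n_2e_r$, with $e_r$ radial and $0\le n_2\le2\chi f'$. The test of $v$ against an angular vector equals
\[
\ell\chi''fn_1^2+2\chi'f'n_1n_2+\frac{\chi f''n_2^2}{\ell}+\frac{\chi f'}{\ell r}
\ \ge\ -C\ell-C\chi f'+\frac{\chi f'}{2\ell}\ \ge\ -C\ell,
\]
for small $\ell$. On the axis $r=0$ only the first term is present. The test of $h(v)$ is therefore at least $h''|\nabla v|^2-C\ell h'$, which is positive for small $\ell$. So the new function is admissible.

Cut most of $\{\chi=1\}$ into intervals $(t,t+\ell)$, and let $S(x)=(t,y)+\ell x$. In $C^2(\Omega^+)$,
\[
h(v)\circ S=h(t+\ell V_\circ)=h(t)+\ell h'(t)\big(V_\circ+O(\ell)\big).
\]
Remove the term $O(\ell)$ on $\Omega$, using a fixed cutoff supported in $\Omega^+$. This preserves admissibility for small $\ell$, and makes $S(\Omega)$ a cell of size $\ell$ and slope $h'(t)$, with $\ell h'(t)<1$. The gradient integral over this cell is $\Gamma_0h'(t)|S(\Omega^+)|$.

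The sets $S(\Omega^+)$ are disjoint and fill a fraction at least $1-2\eta$ of $D$, and $h'(t)\ge|\nabla V(x_0)|-\eta$. So for small $\eta$ and all small $D$, the cells in $D$ carry at least $\frac12(1+\Gamma_0)$ times the original integral $\int_D|\nabla V|$. By Vitali's theorem, finitely many disjoint such balls $D$ carry more than the fraction $2/(1+\Gamma_0)$ of $\int_U|\nabla V|$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{selfsim}]
Lemma \ref{wells}, applied to $V_\circ$ on $\Omega$, gives cells with $\sum_i\gamma_i\theta_i^n>1$. Repeat the same modification, rescaled, in each cell, and continue for $l$ rounds. The final cells are indexed by words of length $l$, and their values of $\gamma\theta^n$ sum to $(\sum_i\gamma_i\theta_i^n)^l$. Size and slope depend only on how often each letter occurs, so the number of pairs $(\theta,\gamma)$ is polynomial in $l$. For large $l$, some pair is shared by $P$ cells with $P\theta^n\gamma>1$. Disjointness gives $P\theta^n<1$, so $\gamma>1$.
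\end{proof}

\subsection{Trees of cells}\label{trees}
Suppose that $V$ is admissible on a closed ball $\overline O$ and has a cell $S_0(\Omega)$, with closure in $O$, of size $\theta_0$ and slope $\gamma_0$. Given integers $0\le J_0\le J'$, call $S=S_0S_{i_1}\cdots S_{i_j}$, and also the set $S(\Omega)$, \emph{selected of generation} $j$ if $j\le J'$ and $i_l=1$ for all $l\le\min(j,J_0)$. Put
\[
\Sigma=\sum_{j<J'}\ \sum_{S\text{ selected of generation }j}\gamma_0\theta_0(\gamma\theta)^j\,w\circ S^{-1}.
\]
Let $j(x)$ be the largest generation of a selected set containing $x$, or $0$ if there is none, and write $j=j(x)$. The terms of generation greater than $j$ vanish on $D(x,c\theta^j)$, and the terms of any one generation have disjoint supports. Hence
\begin{equation}\label{deriv}
|\nabla^l\Sigma|\le C_l\gamma^j\theta^{j(1-l)}\quad\text{on }D(x,c\theta^j),\qquad l\ge1.
\end{equation}
Near $x$, the function $V+\Sigma$ is either $V$ or a rescaled copy of $V_\circ+w$ or $V_\circ$. So the jets
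\begin{equation}\label{jets}
\big(\gamma^{-j}\nabla(V+\Sigma)(x),\ \gamma^{-j}\theta^j\nabla^2(V+\Sigma)(x)\big),\qquad x\in\overline O,
\end{equation}
lie in a compact set of admissible jets. Neither this set nor the constants in \eqref{deriv} depend on $J_0$ or $J'$.

\section{Proof of Proposition \ref{step}}\label{s6}

\subsection{Setting}
Write the points of $S^n$ as $(z,y)\in\mathbb C\times\R^{n-1}$. Our background metric $g_0$ on $M$ will contain an isometric copy of the solid torus $\{|z|\ge s_-\}\subset S^n$. For $s\ge s_-$ we put $M(s)=M\setminus\{|z|>s\}$.

\begin{lemma}\label{background}
There are such a metric $g_0$, round if $M=S^n$, numbers $0<s_-<s_+<1$, smooth functions $V_1,V_2$ near $M(s_+)$, a coordinate ball $O$ with closure in the interior of $M(s_-)$, and a small $C^1$-open neighbourhood $\mathcal U$ of $g_0$, with the following properties.
\begin{itemize}
\item[(i)] For $s_-\le|z|\le s_+$, $V_1=V_2$ is a function of $|z|$, and $V_1-\log|z|$ is strictly decreasing.
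\item[(ii)] On $\overline O$, $V_1=V_2$ is admissible and has a cell. Define $\Sigma$ and $j(x)$ as in Subsection \ref{trees}, both equal to $0$ outside $O$.
\item[(iii)] Let $g\in\mathcal U$, $1\le E\le2$, $x\in M(s_+)$ and $j=j(x)$. If $V_a(x)=\max(V_1(x),V_2(x))$, then $(\gamma\theta)^{-j}(V_a+\Sigma)$ is $(\theta^{-2j}g,\gamma^{-2j}E)$-admissible at $x$. The margin is independent of $g,E,x,J_0,J'$.
\end{itemize}
\end{lemma}

\begin{proof}
There are two constructions, each depending on a small parameter $\varrho$.

\emph{The sphere.} Take $V_1=V_2=|z|^2/\varrho^2$, $s_-=\varrho/4$ and $s_+=\varrho/2$. Then (i) holds. We have $\nabla^2|z|^2=2|dz|^2-2|z|^2g_0$. This form is uniformly positive in the direction of the gradient and in the angular direction of $z$, which lies in $\ker dV_1$. At $z=0$ it is positive on the whole $z$-plane. So $V_1$ is $(g,E)$-admissible on $M(s_+)$, uniformly for $g$ near $g_0$ in $C^1$ and $1\le E\le2$. In the coordinates $x=(z,y_1,\dots,y_{n-2})/\varrho$ we have $V_1=x_1^2+x_2^2$. Let $\overline O$ be a fixed ball in $\{0<x_1^2+x_2^2<1/16\}$, where this function is admissible.

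\emph{A general manifold.} Remove an embedded $S^1\times D^{n-1}$ from $M$. The remainder $M_0$ is connected. Let $t$ be a collar coordinate, with $t\le0$ on $M_0$, running over $[0,3]$ in the removed part. Since $M_0$ is connected and has a boundary, it carries a Morse function $\psi_1$, equal to $t$ near the boundary, with no interior local maximum. Following \cite{Bu}, let $\Theta$ be a diffeomorphism, supported near the critical points, that exchanges each of them with a nearby regular point where $\psi_1$ is larger. Put $\psi_2=\psi_1\circ\Theta$. Then $d\psi_a\ne0$ wherever $\psi_a=\max(\psi_1,\psi_2)$.

Choose a metric $g_1$ on $M_0$ that equals $dt^2+d\vartheta^2+g_{S^{n-2}}$ near the boundary and is Euclidean on a ball $\overline O$ where $\psi_1=\psi_2$. Let $V_a=\eta e^{\tau\psi_a}$, continued by $\eta e^{\tau t}$ for $t\ge0$. Its test is at least $\tau V_a(\tau|d\psi_a|^2-2\|\nabla^2\psi_a\|)$. So for large $\tau$ it is $(g_1,0)$-admissible on the compact set where $\psi_a=\max(\psi_1,\psi_2)$. Fix $\eta$ with $\eta\tau e^{3\tau}<1/4$.

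Set $g_0=\varrho^2g_1$ on $M_0$. For $0\le t\le3$, set
\[
g_0=\varrho^2dt^2+f_1(t)^2d\vartheta^2+f_2(t)^2g_{S^{n-2}}.
\]
Here $f_1,f_2>0$ and $f_1'\ge0$; both equal $\varrho$ near $t=0$; and $f_1=\sin\varrho t$, $f_2=\cos\varrho t$ for $t\ge2$. The last piece is round, with $|z|=\sin\varrho t$, and we continue it by the round solid torus. Take $s_-=\sin2\varrho$ and $s_+=\sin3\varrho$. Property (i) holds for small $\varrho$, since $\varrho\cot3\varrho>1/4$. For $0\le t\le3$ the Hessian of $V_a$ is positive on $\partial_t$ and nonnegative on $\partial_\vartheta$, so $V_a$ is $(g_0,E)$-admissible for all $E$. On $M_0$ we need $(g_1,\varrho^2E)$-admissibility, which holds for small $\varrho$.

\emph{The cell.} In both cases, use Lemma \ref{wells} to modify $V_1=V_2$ inside $O$ and create a cell. This modification does not depend on $\varrho$, and $\varrho^{-2}g_0$ tends to the Euclidean metric on $\overline O$ as $\varrho\to0$. In the coordinates $x/\theta^j$, property (iii) on $\overline O$ asks that the jets \eqref{jets} be admissible for a nearly Euclidean metric and an energy at most $2\varrho^2$. By compactness this holds, with a uniform margin, if we take first $\varrho$ and then $\mathcal U$ small.
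\end{proof}

Let $\mathcal G$ consist of the metrics in $\mathcal U$ that agree with $g_0$ outside $M(s)$ for some $s<s_+$. Fix $g\in\mathcal G$ and numbers $s_-<s_0<s_1<\dots<s_6<s_+$ such that $g=g_0$ on $\{|z|\ge s_0\}$. Add a common constant to $V_1$ and $V_2$ so that they equal $\log|z|$ at $|z|=s_2$.

We fix a large order of accuracy $d$, and then a large integer $k$, depending on $g$, the $s_i$ and $d$. \emph{Exponents in expressions such as $k^{C}$ or $k^{C_l}$ never depend on $d$.} The letter $C_0$ denotes constants that depend only on the data of Lemma \ref{background}. Put $\lambda=k(k+n-1)$, so that $(\Delta_g+\lambda)z^k=0$ on $\{|z|\ge s_0\}$.

\subsection{The choice of the tree}
Let $J$ be the largest integer with $\theta^J\ge1/k$. Generation $J$ is thus the wavelength generation. Define $\sigma>0$ by $(\gamma\theta)^\sigma=\gamma^{-1/2}$, and let $J'=J+\lfloor\sigma J\rfloor$. Then
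\begin{equation}\label{Tj}
T_j:=k(\gamma\theta)^j\ge\gamma^{J/2}\ge k^c\quad(j\le J'),\qquad\theta^{-J'}\le k^C,\qquad k\theta^{J'}\to0.
\end{equation}
Note that $1<\Gamma<P$. Let $J_0\le J$ be the least integer with $P^{J_0}\ge\Gamma^J$. If $\nu_j$ is the number of selected sets of generation $j$, then
\[
\mu_j:=\nu_j\theta^{nj}\gamma^j=\Gamma^jP^{-\min(j,J_0)}.
\]
This equals $(\Gamma/P)^j$ for $j\le J_0$, and lies between $\Gamma^{j-J}/P$ and $\Gamma^{j-J}$ for $j\ge J_0$. Consequently, for some $\epsilon=\epsilon(n)>0$,
\begin{equation}\label{mass}
\sum_{j\le J}\mu_j\le C_0,\qquad\mu_{J'}\ge k^{3\epsilon}.
\end{equation}
Put $V=\max(V_1,V_2)+\Sigma$. Let $\mathcal V=V$ on $M(s_2)$ and $\mathcal V=\log|z|$ elsewhere. By (i), $\mathcal V=\max(V,\log|z|)$ for $s_-\le|z|\le s_+$. The Lipschitz constants of $V$ and $\mathcal V$ are at most $k^C$.

\subsection{A quasimode}
The following lemma is proved in Section \ref{s7}.

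\begin{lemma}\label{beam}
Consider a family of triples $(g,V,E)$ on a fixed ball about $0\in\R^n$, in normal coordinates at $0$, with $V(0)=0$ and $0\le E\le2$. Suppose that $g,g^{-1},V$ are uniformly bounded in every $C^l$, and that $V$ is $(g,E)$-admissible at $0$ with a fixed margin. For each $d$ and all large $T$, uniformly in the family, there are smooth complex functions $b_1,\dots,b_n$, supported in $\{|y|\le T^{-1/3}\}$, such that
\begin{itemize}
\item[(i)] $|\nabla^lb_i|\le C_{l,d}T^le^{TV}$, and $|\nabla^l(\Delta_g+T^2E)b_i|\le T^{-d}e^{TV}$ for $l\le d$;
\item[(ii)] $|\nabla b_i|\le3T(|\nabla V|+\sqrt E)|b_i|+T^{-d}e^{TV}$;
\item[(iii)] $\max_i|tb_i(0)+v\cdot\nabla b_i(0)|\ge c(|t|/T+|v|)$ for all $(t,v)\in\R\times\R^n$.
\end{itemize}
\end{lemma}

At $x\in M(s_3)$, let $j=j(x)$ and choose $a$ as in Lemma \ref{background}(iii). Apply Lemma \ref{beam} to the triple
\[
\theta^{-2j}g,\qquad(\gamma\theta)^{-j}\big(V_a+\Sigma-V(x)\big),\qquad\gamma^{-2j}\lambda/k^2,
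\]
with $T=T_j$, and multiply the resulting functions by $e^{kV(x)}$. The hypotheses hold by \eqref{deriv} and Lemma \ref{background}. Recall that $V_a+\Sigma\le V$. By \eqref{Tj}, a sufficiently high accuracy in the lemma yields functions $b$, supported in the interior of $M(s_4)$, that satisfy at every point, for $l\le d$,
\begin{equation}\label{bounds}
\begin{gathered}
|\nabla^lb|\le k^{C_l}e^{kV},\qquad|\nabla^l(\Delta_g+\lambda)b|\le k^{-d}e^{kV},\\
|\nabla b|\le C_0k\gamma^{j(\cdot)}|b|+k^{-d}e^{kV}.
\end{gathered}
\end{equation}
The lower bound (iii) persists, up to a power of $k$, within distance $k^{-C}$ of the centre. Let $x$ range over a net of polynomially small mesh. We obtain functions $b_\nu$, $1\le\nu\le k^C$, with
\begin{equation}\label{span}
\sum_\nu|tb_\nu+v\cdot\nabla b_\nu|^2\ge k^{-C}e^{2kV}(t^2+|v|^2)\qquad\text{on }M(s_3).
\end{equation}

Add $b_0=\chi z^k$, where $\chi$ is a cutoff equal to $0$ on $M(s_0)$ and to $1$ outside $M(s_1)$. On the support of $d\chi$, $|z|^k$ is exponentially smaller than $e^{kV}$. So $b_0$ satisfies \eqref{bounds} with $\mathcal V$ in place of $V$. For $W=(\sum_{\nu\ge0}|b_\nu|^2)^{1/2}$ and $d$ large, it follows that
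\begin{equation}\label{W}
k^{-C}e^{k\mathcal V}\le W\le k^Ce^{k\mathcal V},\qquad|\nabla\log W|\le C_0k\gamma^{j(\cdot)}\qquad\text{on }M.
\end{equation}

Let $\hat B_p$ be the $g$-ball of radius $3\lambda^{-1/2}$ about $p$.

\begin{lemma}\label{random}
There are complex numbers $a_\nu$, with $|a_\nu|\le k$ and $|a_0|\ge1/k$, such that $u=\re\sum_{\nu\ge0}a_\nu b_\nu$ satisfies
\begin{gather}
|u|+|\nabla u|\ge k^{-C}e^{k\mathcal V}\quad\text{on }M(s_+),\label{jet}\\
\int_M\Big(\log^+\frac{\fint_{\hat B_p}u^2}{\sup_{\hat B_p}W^2}+\log^+\frac{W(p)}{|u(p)|}\Big)dV(p)\le C_0.\label{logs}
\end{gather}
\end{lemma}

\begin{proof}
Let the real and imaginary parts of the $a_\nu$ be independent standard Gaussians. The bounds on the coefficients hold with probability tending to $1$. The variable $u(p)$ is Gaussian with variance $W(p)^2$, so the integrand in \eqref{logs} has expectation at most $2$. Thus \eqref{logs} holds with probability at least $\frac12$.

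On the sphere,
\begin{equation}\label{grad}
|\nabla\re(a_0z^k)|^2=k^2\big(|a_0|^2|z|^{2k-2}-(\re a_0z^k)^2\big)\ge k^2|a_0|^2|z|^{2k-2}(1-|z|^2).
\end{equation}
Given the coefficient bounds, this term dominates all others wherever $k(\mathcal V-V)\ge C_1\log k$, for a large $C_1$. So \eqref{jet} holds there.

The rest of $M(s_+)$ lies in $M(s_3)$. At each of its points, by \eqref{span}, the Gaussian vector $e^{-k\mathcal V}(u,\nabla u)\in\R^{n+1}$ has covariance at least $k^{-C}$. It therefore has length below $2\eta$ with probability at most $k^C\eta^{n+1}$. Under the coefficient bounds, its length is a $k^C$-Lipschitz function. A net of mesh $\eta k^{-C}$ has at most $k^{C'}\eta^{-n}$ points. So the probability that the coefficient bounds hold and the length falls below $\eta$ somewhere is at most $k^{C''}\eta$. Take $\eta=k^{-C''-1}$.
\end{proof}

\subsection{Correcting the metric}
Call a function or tensor \emph{negligible} if, for any given $l$, its $C^l$ norm is at most $k^{-l}$ once $d$ and then $k$ are large enough. The error $R=(\Delta_g+\lambda)u$ is supported in the interior of $M(s_4)$. Put
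\[
e=-\frac R{|\nabla u|^2+\lambda u^2},\qquad\varsigma=1+eu,\qquad q_0=\varsigma-\lambda^{-1}\dv(e\nabla u).
\]
Then
\[
\dv(\varsigma\nabla u)+\lambda q_0u=R+e(|\nabla u|^2+\lambda u^2)=0.
\]
By \eqref{bounds} and \eqref{jet}, the functions $\varsigma-1$ and $q_0-1$ are negligible, since the factors $e^{k\mathcal V}$ cancel. For $g_1=\varsigma^{2/(n-2)}g$ the equation becomes $\Delta_{g_1}u+\lambda q_1u=0$, where $q_1=\varsigma^{-n/(n-2)}q_0$. It remains to remove the density $q_1$.

For any $\psi>0$, the metric $g_2=\psi^{4/(n-2)}g_1$ and the function $\phi=u/\psi$ satisfy
\[
\Delta_{g_2}\phi+\lambda q_2\phi=0,\qquad q_2=\psi^{-4/(n-2)}\Big(q_1+\frac{\Delta_{g_1}\psi}{\lambda\psi}\Big).
\]
The condition $q_2=1$ reads $\lambda^{-1}\Delta_{g_1}\psi=\psi^{(n+2)/(n-2)}-q_1\psi$. The minimum and the maximum of $q_1^{(n-2)/4}$ are a constant subsolution and a constant supersolution. So there is a smooth solution $\psi_0$ on $M$ lying between them. Elliptic estimates, which lose a fixed power of $k$ for each derivative, show that $\psi_0-1$ is negligible.

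Take $\psi=1+\chi_1(\psi_0-1)$, where $\chi_1=1$ near $M(s_4)$ and $\chi_1$ is supported in the interior of $M(s_5)$. Then $q_2-1$ is negligible and is supported in $\{s_4<|z|<s_5\}$. There $u=\re(a_0z^k)$. By \eqref{grad}, $\omega=d\phi/|d\phi|_{g_2}$ is well defined on this shell, and its derivatives are bounded by powers of $k$. Set
\[
g_3=q_2\,\omega\otimes\omega+q_2^{1/(n-1)}(g_2-\omega\otimes\omega)
\]
on the shell, and $g_3=g_2$ elsewhere. This multiplies the volume form by $q_2$ and divides the gradient of $\phi$ by $q_2$. Hence
\[
\Delta_{g_3}\phi=q_2^{-1}\Delta_{g_2}\phi=-\lambda\phi.
\]
The difference $g_3-g$ is negligible and is supported in $M(s_5)$. By \eqref{jet} and \eqref{grad}, $0$ is a regular value of $\phi$.

\subsection{Making the eigenvalue simple}
Suppose that $v$ is a $\lambda$-eigenfunction of $g_3$ that is not a multiple of $\phi$. Take a ball $B\subset\{s_5<|z|<s_6\}$ on which $d\phi\wedge d|z|\ne0$, and let $v'$ be the component of $\nabla v$ orthogonal to $\nabla\phi$.

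If $v'=0$ on $B$, then locally $v=F(\phi)$, and $F''(\phi)|\nabla\phi|^2=\lambda(\phi F'(\phi)-F(\phi))$. By \eqref{grad}, $|\nabla\phi|$ is not locally constant on the level sets of $\phi$. So both sides vanish, and $v$ is a multiple of $\phi$ on an open set. This contradicts unique continuation.

Thus $v'\not\equiv0$. Let $\Pi$ be the projection onto $(\nabla\phi)^\perp$, and let $\chi_2\ge0$ be a cutoff in $B$ with $\chi_2v'\not\equiv0$. The endomorphism $h=\chi_2\big(v'\otimes v'-\frac{|v'|^2}{n-1}\Pi\big)$ is symmetric, trace-free and kills $\nabla\phi$. So the metrics $g_3(e^{th}\cdot,\cdot)$ all have the same volume form, and all have $\phi$ as a $\lambda$-eigenfunction. Moreover
\[
\int\langle h\nabla v,\nabla v\rangle=\frac{n-2}{n-1}\int\chi_2|v'|^4>0.
\]
By analytic perturbation theory, some eigenvalue branch leaves $\lambda$ with nonzero speed. Hence the multiplicity drops for small $t\ne0$. After finitely many such steps, in disjoint balls, $\lambda$ is simple. The resulting metric $g'$ lies in $\mathcal G$ and is as close to $g$ as we wish.

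\subsection{The average growth}
The local maximum estimate for $\phi$, whose constant is uniform on $\mathcal U$, and the bounds $\frac12\le\psi\le2$ give
\[
\sup_{B_p(\lambda^{-1/2})}|\phi|^2\le C_0\fint_{\hat B_p}u^2,
\]
where the ball on the left is taken for $g'$. By \eqref{logs},
\[
\bar A(\lambda)\le C_0+C_0\int_Mo(p)\,dV(p),\qquad o(p)=\sup_{\hat B_p}\log W-\log W(p).
\]
Let $j$ be the largest generation $j\le J$ having a selected set that meets $\hat B_p$, or $0$ if there is none.

If $j<J$, then \eqref{W} gives $o(p)\le C_0\gamma^j$. Suppose that $j=J$. The function $V_1$ and the terms of $\Sigma$ of generation less than $J$ have total gradient at most $C_0\gamma^J$. The remaining terms have total size at most $C_0(\gamma\theta)^J\le C_0\gamma^J/k$. So $k\mathcal V$ oscillates by at most $C_0\gamma^J$ on $\hat B_p$, and \eqref{W} gives $o(p)\le C_0\gamma^J+C\log k\le C_0\gamma^J$.

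Since $\lambda^{-1/2}\le\theta^J$, the points $p$ with a given $j\ge1$ have volume at most $C_0\nu_j\theta^{nj}$. By \eqref{mass},
\[
\bar A(\lambda)\le C_0+C_0\sum_{j\le J}\mu_j<C_*,
\]
where $C_*$ does not depend on $g$.

\subsection{The nodal volume}
Each selected set of generation $J'$ is a cell of $V$. In the coordinates of $O$, it contains a ball $D(x,5r)$ with $r=c\theta^{J'}$. Since $\partial_1V_\circ=1$,
\[
k\Big(\sup_{D(x,3r/4)}V-\sup_{D(x,r/2)}V\Big)\ge cT_{J'}.
\]
We have $|u|\le k^Ce^{kV}$ on $O$. On the other hand, by \eqref{jet} and the bound on $\nabla^2u$, within distance $r/4$ of any $y\in D(x,3r/4)$ there is a point where $|u|\ge k^{-C}e^{kV(y)}$: if $u(y)$ is too small, move a polynomially small distance along $\pm\nabla u(y)$. By \eqref{Tj},
\[
\log\frac{\sup_{D(x,r)}|\phi|}{\sup_{D(x,r/2)}|\phi|}\ge cT_{J'}-C\log k\ge\frac c2T_{J'}.
\]
As $\lambda r^2\to0$, Theorem \ref{local}(b) applies to $y\mapsto\phi(x+ry)$. It shows that the nodal volume in the cell is at least $cT_{J'}r^{n-1}$. Summing over the cells and using \eqref{mass},
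\[
\HH(Z_\lambda)\ge c\,\nu_{J'}T_{J'}\theta^{(n-1)J'}=ck\mu_{J'}\ge ck^{1+3\epsilon}>\lambda^{1/2+\epsilon}.
\]
This proves Proposition \ref{step}. \qed

\section{Wave packets in the spirit of H\"ormander}\label{s7}

For completeness we prove Lemma \ref{beam}. The construction goes back to \cite{H}, and a similar version is used in \cite{O3}. Products of complex vectors are bilinear.

\subsection{The Hessian of the phase}
Let $p=\nabla V(0)$ and $S=\nabla^2V(0)$. Let $\xi$ be the vector given by admissibility, and put $\zeta=p+i\xi$. Then $\zeta\cdot\zeta=-E$, and the margin gives $|\xi|\ge c$. We claim that there is a complex symmetric matrix $H$ with $H\zeta=0$ and $\re H<S$.

If $p\ne0$, choose $\kappa>0$ so that $H_1=S-\kappa I$ satisfies $H_1(p,p)+H_1(\xi,\xi)=0$. This identity is precisely the condition for a real symmetric $H_2$ to exist with $H_2\xi=H_1p$ and $H_2p=-H_1\xi$. Take $H=H_1+iH_2$. If $p=0$, then $S(\xi,\xi)>0$, and we take for $H$ a large negative multiple of the projection onto $\xi^\perp$.

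The map $H\mapsto H\zeta$ is onto, so a solution persists when $(\zeta,S)$ is perturbed. By compactness we may arrange that $\|H\|\le C$ and $\re H\le S-cI$, uniformly in the family.

\subsection{The packets}
We have
\[
(\Delta_g+T^2E)(ae^{T\Phi})=e^{T\Phi}\big[T^2(\langle\nabla\Phi,\nabla\Phi\rangle+E)a+T(2\langle\nabla\Phi,\nabla a\rangle+a\Delta_g\Phi)+\Delta_ga\big].
\]
Start with $\Phi=\zeta\cdot y+\frac12Hy\cdot y$. In normal coordinates, $\langle\nabla\Phi,\nabla\Phi\rangle+E=O(|y|^2)$. The operator $\zeta\cdot\nabla$ maps homogeneous polynomials of degree $l+1$ onto those of degree $l$, with a uniformly bounded right inverse. So for any $L$ we can add terms of degree at least three to $\Phi$, one degree at a time, until the error is $O(|y|^L)$. In the same way we find polynomials $a_0,\dots,a_L$, with $a_0(0)=1$ and $a_j(0)=0$ for $j\ge1$, such that
\[
2\langle\nabla\Phi,\nabla a_j\rangle+a_j\Delta_g\Phi+\Delta_ga_{j-1}=O(|y|^L),\qquad a_{-1}=0.
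\]
Put
\[
b=\chi(T^{1/3}y)\,e^{T\Phi}\sum_{j=0}^LT^{-j}a_j,
\]
where $\chi$ is supported in the unit ball and equals $1$ near $0$.

Near $0$ we have $\re\Phi\le V-c|y|^2$. Also $|y|^Le^{-cT|y|^2}\le C_LT^{-L/2}$, and derivatives of the cutoff occur only where $e^{-cT|y|^2}\le e^{-c'T^{1/3}}$. This gives (i) for $L$ large in terms of $d$. On the support of $b$, the amplitude is $1+o(1)$, while $|\nabla\Phi|=|\zeta|+o(1)$ and $|\nabla V|=|p|+o(1)$. Since $c\le|\zeta|\le\sqrt2(|p|+\sqrt E)$, we get (ii).

\subsection{The jets at the centre}
The vector $\nabla a_0(0)$ is constrained only by its product with $\zeta$. Let $\eta_1,\dots,\eta_{n-1}$ be a Hermitian orthonormal basis of $\{\eta:\eta\cdot\zeta=0\}$, and let $\eta_n=0$. We obtain $n$ packets with
\[
b_i(0)=1,\qquad\nabla b_i(0)=T\zeta+\eta_*+\eta_i+O(1/T),
\]
where $\eta_*$ is bounded and independent of $i$.

Let $\delta$ be the maximum in (iii). Taking differences gives $|v\cdot\eta_i|\le2\delta+C|v|/T$. So $v=\sigma\zeta+v'$, with $\sigma\in\mathbb C$ and $|v'|\le C(\delta+|v|/T)$. Taking an imaginary part gives $|v\cdot\xi|\le(\delta+C|v|)/T$. Since $v\cdot\xi=i\sigma|\xi|^2+v'\cdot\xi$, it follows that $|v|\le C(\delta+|v|/T)$. For large $T$ we conclude that $|v|\le C\delta$, and then that $|t|\le CT\delta$. This is (iii). \qed

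\section{Discussion}\label{s8}

\subsection{The role of the dimension}
The hypothesis $n\ge3$ enters the profile at two points. A well needs an angular direction, and the flattening needs two directions tangent to the level set, each of which keeps the test positive while the other is altered. By \eqref{RF}, no version of Theorem \ref{t2} can hold on a surface.

\subsection{Higher moments}
We have not determined the best exponent $\epsilon(n)$ in Theorem \ref{t2}, and the one obtained here is very small. There is a related problem at the wavelength scale. Logunov's local polynomial bound \cite{L1} shows that, for some $s=s(n)$,
\[
\HH(Z_\lambda)\le C\lambda^{1/2}\int_M\big(1+\beta(p,k_0\lambda^{-1/2})\big)^s\,dV(p).
\]
On surfaces one may take $s=1$. By Theorem \ref{t2}, this is impossible for $n\ge3$.

\begin{question}
For $n\ge3$, what is the infimum of the exponents $s$ for which this inequality holds on every closed smooth $n$-manifold?
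\end{question}

\end{document}
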